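\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\allowdisplaybreaks

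\title{Global stability of vortex sheets and Alfv\'en discontinuities\\ of arbitrary strength in ideal incompressible MHD\\ with a transversal magnetic field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study three-dimensional ideal incompressible magnetohydrodynamics near planar flows that are crossed by the magnetic field. The profiles are monotone, of arbitrary size, and may be discontinuous. We prove that perturbations which are small in a scale invariant norm give global solutions that stay small and scatter. All planar Riemann data with a nonzero normal field are covered. Thus Alfv\'en discontinuities of any strength are nonlinearly stable, and an arbitrarily weak transversal field stabilizes a vortex sheet for all time. The proof couples a weighted high order energy estimate, whose ghost weight is built from the profile itself, with a low order flux estimate.\\
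\emph{keywords}: Ideal MHD; Alfv\'en discontinuity; Kelvin--Helmholtz instability; null condition; global existence.\\
\emph{2020 MSC}: 35Q35; 76W05; 76E25; 35R35.
\end{abstract}

\section{Introduction}

For ideal incompressible magnetohydrodynamics (MHD), Bardos, Sulem and Sulem \cite{BSS} proved that small localized perturbations of a constant magnetic field exist globally. Later proofs and extensions are given in \cite{CL,HXY,WZ}. Alfv\'en waves do not decay, but only waves running in opposite directions interact, and these separate. The same mechanism governs one-dimensional wave equations with null conditions. There it is captured by the weighted energies of Luli, Yang and Yu \cite{LYY} and the space-time energies of Zha \cite{Zha20}, and it also gives the stability of large traveling waves \cite{AW,CS}. On the half line, Zha \cite{Zha24} closed the quasilinear estimates by coupling two energies of different orders that carry different weights.

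Much less is known about discontinuous MHD flows. If the field is tangent to the discontinuity, one has a current-vortex sheet. These exist locally in time under the Syrovatskii condition \cite{SWZ}. Global solutions near a constant field were found in two dimensions by Cai and Lei \cite{CL24}, and by Cai \cite{Cai} for a plasma-vacuum interface. If the field crosses the discontinuity and the density is constant, one has an Alfv\'en (or rotational) discontinuity, a free surface through which the fluid flows. Its linear stability in an incompressible fluid goes back to Syrovatskii \cite{Syr}, while in a compressible fluid it can be violently unstable \cite{IT}. Ruan and Trakhinin \cite[Section 4.2]{RT}, writing on the compressible system, point out that even the local existence of nonplanar Alfv\'en discontinuities is unclear. We know of no nonlinear result for them in the incompressible case either.

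This question contains a basic one about the Kelvin--Helmholtz instability. Without a magnetic field the vortex sheet problem is ill-posed \cite{CO}. A planar sheet crossed by a field splits at once into two Alfv\'en discontinuities, which carry its vorticity away; see \cite{WPS} for a linear analysis of this effect at an impulsively accelerated interface. One would like to know whether the splitting survives a corrugation of the sheet, and whether the flow is then stable for all time, even if the field is weak compared with the shear. We answer both questions affirmatively in three dimensions, for sheets and for monotone shear layers of any thickness. For the linear theory of monotone shear flows in two-dimensional MHD, see \cite{Li}.

The results are stated next. Section \ref{sec2} reduces the equations to a fixed point problem and contains the energy estimate. The proofs are completed in Section \ref{sec3}.

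\subsection{Main result}

The velocity $u$, the magnetic field $B$ and the total pressure $P$ satisfy, on $\R^+\times\R^3$,
\begin{equation}\label{mhd}
\begin{gathered}
u_t+u\cdot\nabla u-B\cdot\nabla B+\nabla P=0,\qquad B_t+u\cdot\nabla B-B\cdot\nabla u=0,\\
\dv u=\dv B=0 .
\end{gathered}
\end{equation}
Any two functions $h^\pm:\R\to\R^2$ of bounded variation give a planar weak solution
\begin{equation}\label{planar}
\bar u\pm\bar B=\big(h^\pm(x_3\pm t),\pm1\big),\qquad \bar P=0 .
\end{equation}
The normal field has been set equal to $1$. Any nonzero value reduces to this one by rescaling, and a weak field then corresponds to large $h^\pm$. For some $M\ge1$, which may be as large as we please, we assume that
\begin{equation}\label{mono}
k\cdot h^\pm\ \text{is monotone for every }k\in\R^2,\qquad \sup|h^\pm|+\mathrm{TV}(h^\pm)\le M .
\end{equation}
This holds for all \emph{Riemann data}, that is, when $h^\pm$ are constant on each side of $0$. If moreover $h^-$ is constant, \eqref{planar} is a single Alfv\'en discontinuity. If instead $h^+=h^-$, it starts from a vortex sheet in a uniform field. The choice $h^\pm=(U,0)$ with $U$ monotone gives a shear layer.

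We use Lagrangian labels $(y,s)\in\R^2\times\R$, where $s$ runs along the field lines. The flow map $X(t,y,s)$ satisfies
\begin{equation}\label{flow}
X_t=u\circ X,\qquad X_s=B\circ X .
\end{equation}
With $\Box=\partial_t^2-\partial_s^2$, $\nabla=(\nabla_y,\partial_s)$ and $p=P\circ X$, the system \eqref{mhd} becomes
\begin{equation}\label{lag}
(\nabla X)^T\Box X+\nabla p=0,\qquad \det\nabla X=1 .
\end{equation}
The flow map of \eqref{planar} is
\[
\bar X=(y+\Phi(t,s),s),\qquad \Phi=\frac12\int_0^{s+t}h^+-\frac12\int_0^{s-t}h^- .
\]
We write $X=\bar X+Y$ and prescribe
\begin{equation}\label{data}
t=0:\qquad X=X_0=\bar X(0)+Y_0,\qquad X_t=X_1=\bar X_t(0)+Y_1,
\end{equation}
where $Y_0$ is Lipschitz. The data must obey the incompressibility constraints
\begin{equation}\label{constr}
\det\nabla X_0=1,\qquad \dv\big((\nabla X_0)^{-1}X_1\big)=0 .
\end{equation}
The second of these says that the initial velocity is divergence free. No compatibility condition is imposed at a discontinuity.

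Write $f(y,s)=\int e^{ik\cdot y}\hat f(k,s)\,dk$. Let $\|\cdot\|_1$ be the total mass of a measure in $s$, which for a function is its $L^1$ norm. Define
\begin{gather*}
\|f\|_{\cA}=\int\sup_s|\hat f(k,s)|\,dk,\qquad
\|f\|_{\cB}=\int\big(|k|\,\|\hat f(k)\|_1+\|\partial_s\hat f(k)\|_1\big)\,dk,\\
\|(Y_0,Y_1)\|_{\cI}=\|\nabla_yY_0\|_{\cA}+\|\partial_sY_0\|_{\cB}+\|Y_1\|_{\cB}.
\end{gather*}
These norms are invariant under dilations of the flow. Elements of $\cB$ may jump in $s$, and
\begin{equation}\label{emb}
\|f\|_{L^\infty}\le\|f\|_{\cA}\le\|f\|_{\cB}\le C\|\langle s\rangle\nabla f\|_{L^2_sH^2_y}
\end{equation}
for $f\in\cB$.

\begin{thm}\label{main}
For every $M\ge1$ there are positive constants $\varepsilon_0$ and $C$, depending only on $M$, with the following property. Assume \eqref{mono}, \eqref{constr} and
\[
\varepsilon:=\|(Y_0,Y_1)\|_{\cI}\le\varepsilon_0 .
\]
Then the problem \eqref{lag}, \eqref{data} has exactly one global solution such that $\int_0^T\|\Box Y\|_{\cB}\,dt<\infty$ for all finite $T$. It satisfies
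\begin{equation}\label{bound}
\sup_{t\ge0}\big(\|\nabla Y\|_{\cA}+\|Y_t\|_{\cB}+\|Y_s\|_{\cB}\big)+\int_0^\infty\|\Box Y\|_{\cB}\,dt\le C\varepsilon,
\end{equation}
and in these norms it is a Lipschitz function of the data. The maps $X(t,\cdot)$ are uniformly bi-Lipschitz, and \eqref{flow} defines a bounded weak solution of \eqref{mhd} with $\nabla P\in L^1(\R^+;L^\infty)$. The solution scatters: $(Y_t\pm Y_s)(t,y,s\mp t)$ converges in $\cB$ as $t\to\infty$.
\end{thm}

The threshold $\varepsilon_0$ does not depend on the thickness of the layer. We record the two main cases.

\begin{cor}[Vortex sheets and Alfv\'en discontinuities]\label{cor1}
In Theorem \ref{main}, let $h^\pm$ be Riemann data with jumps $[h^\pm]$. Assume that, for almost every $k$, the measures $\partial_s\hat Y_1$ and $\partial_s\widehat{\partial_sY_0}$ are absolutely continuous on $s\ne0$. Then for $t>0$ the surfaces
\[
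\Gamma^\pm(t)=X\big(t,\R^2\times\{\mp t\}\big)
\]
are $C^1$ graphs of slope $O(\varepsilon)$. The field $u\pm B$ is continuous off $\Gamma^\pm(t)$, and its one-sided limits on $\Gamma^\pm(t)$ differ by $([h^\pm],0)+O(\varepsilon)$. The front $\Gamma^\pm(t)$ moves with velocity $u\mp B$, and $\nabla_yX(t,y,\mp t)$ converges uniformly as $t\to\infty$. If also $\partial_y^\alpha(Y_0,Y_1)\in\cI$ for $|\alpha|\le\ell$, with no smallness required, the fronts are $C^{\ell+1}$ uniformly in time.
\end{cor}

For example, take $B_0=e_3$, a sheet $x_3=\gamma(x_1,x_2)$, and irrotational flow on both sides with far-field velocities $\pm(U_0,0)$. Remark \ref{KH} constructs such data for every $U_0\in\R^2$ and every $\gamma$ with $\int|k||\hat\gamma|\,dk$ small enough, and Corollary \ref{cor1} applies to them.

\begin{cor}[Smooth layers]\label{cor2}
Let $h^\pm$ satisfy \eqref{mono}, be smooth, and have compactly supported derivatives. Let $v_0,b_0\in C_c^\infty(\{|x|<R\})$ be divergence free, with $C^3$ norms below a positive constant depending on $h^\pm$ and $R$. Then \eqref{mhd} has a global solution with data $(\bar u(0)+v_0,\bar B(0)+b_0)$. It satisfies \eqref{bound} with $\varepsilon\le C_{h,R}\|(v_0,b_0)\|_{C^3}$, and all spatial derivatives of $u$ and $B$ are bounded on $\R^+\times\R^3$.
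\end{cor}

In \cite{BSS,CL,HXY,WZ} both Els\"asser fields $u\pm B$ are nearly constant, and the linearized problem is free transport. Here both may be large and discontinuous. The linearized problem then has large, nonlocal, time dependent coefficients, which are measures when the profiles jump. The main task is to bound its solutions uniformly in time and in the frequency $k$.

For this we use two coupled estimates of different orders with different weights, which resemble the scheme of Zha \cite{Zha24}, and, following that paper, a multiplier that is the product of a growing weight and a ghost weight in the sense of Alinhac \cite{Al}. Our high order estimate is an exponentially weighted $H^1$ energy estimate for one family of waves. The rough part of the wave enters it only through a low order space-time norm. In return it gives pointwise localization, which closes an unweighted low order estimate for the fluxes of both families. The new observation is that the ghost weight can be built from the large profile itself. The dangerous pressure term then cancels, up to a derivative of the other weight. This is a positive commutator argument in the spirit of Kato \cite{Ka}. It is where monotonicity enters, and Remark \ref{jet} shows that the linear estimate can fail without it.

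Several other tools are borrowed. Writing \eqref{lag} as a wave equation coupled to a div-curl system, with the volume constraint recovered afterwards, is due to H.~Zhang \cite{Zh} and Giardi \cite{Gi}, in the local theory for a constant initial field. The $L^1$ estimate for transversal interactions is a form of Glimm's \cite{Gl}; see also \cite{Zhou}. Wiener algebras were used for vortex sheets in \cite{DR}, and we obtain higher regularity by Angenent's parameter trick \cite{An}. We note that uniqueness is proved in the Lagrangian class of Theorem \ref{main}, and not among all weak solutions of \eqref{mhd}.

\section{Preliminaries}\label{sec2}

\subsection{Notations}

Constants $C$ depend only on $M$. In particular they do not depend on $T\in(0,\infty]$. We write $v=(v',v_3)$ for vectors in $\R^3$, and $L_\pm=\partial_t\pm\partial_s$. Functions of $s$ with bounded variation are taken right continuous. Functions of $(t,k,s)$ are jointly measurable, and measures in $s$ depend weakly measurably on $(t,k)$. Set
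\[
\|F\|_{\cM}=\int\|\hat F(k)\|_1\,dk,\qquad \|g\|_{\cN_T}=\int_0^T\|g\|_{\cB}\,dt .
\]
Products become convolutions in $k$, so
\begin{equation}\label{alg}
\|fF\|_{\cM}\le\|f\|_{\cA}\|F\|_{\cM}.
\end{equation}
Bounded functions of $(t,s)$ also act boundedly on $\cM$. Let $\cS_T$ be the Banach space of pairs $(\Omega,r)$, where $\Omega$ is a closed $2$-form in $(y,s)$ and $r$ is a scalar, with norm $\int_0^T(\|\Omega\|_{\cM}+\|r\|_{\cM})\,dt$.

Given $(Y_0,Y_1)\in\cI$ and $g\in\cN_T$, let $Y$ solve $\Box Y=g$ with these data. Such $Y$, taken modulo constants, form a Banach space $\cX_T$ with norm
\[
\|Y\|_{\cX_T}=\|(Y_0,Y_1)\|_{\cI}+\|g\|_{\cN_T}.
\]
We put $Z^\pm=L_\pm X$ and $\zeta^\pm=L_\pm Y$. Then $Z^\pm=(h^\pm(s\pm t),\pm1)+\zeta^\pm$ and
\begin{equation}\label{duh}
\zeta^\pm=\zeta_0^\pm(y,s\pm t)+I^\pm g,\qquad I^\pm g(t,s)=\int_0^tg\big(t',s\pm(t-t')\big)\,dt',
\end{equation}
where $\zeta_0^\pm=Y_1\pm\partial_sY_0$. We write $dh^\pm$ for the measure $\partial_s\big(h^\pm(s\pm t)\big)$.

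The null structure is used through one identity. If $\mu\ge0$ is a finite measure and $n\ge0$ is a function on $\R$, then
\begin{equation}\label{null}
\int_\R\int_\R n(s\mp t)\,d\mu(s\pm t)\,dt=\tfrac12\|\mu\|_1\|n\|_1 .
\end{equation}

\subsection{Pointwise and product estimates}

\begin{Lemma}\label{lem1}
For $Y,\widetilde Y\in\cX_T$ we have
\begin{gather}
\sup_{t<T}\big(\|\nabla Y\|_{\cA}+\|\zeta^+\|_{\cB}+\|\zeta^-\|_{\cB}\big)\le C\|Y\|_{\cX_T},\label{p1}\\
\int_0^T\|\nabla\zeta^\pm\otimes\nabla_y\widetilde\zeta^\mp\|_{\cM}\,dt\le C\|Y\|_{\cX_T}\|\widetilde Y\|_{\cX_T},\label{p2}\\
\int_0^T\|dh^\pm\otimes\nabla_y\zeta^\mp\|_{\cM}\,dt\le C\|Y\|_{\cX_T}.\label{p3}
\end{gather}
For almost every $k$, the function $\widehat{\nabla_yY}(t,k,\cdot)$ is continuous.
\end{Lemma}

\begin{proof}
Define measures $\mu_k^\pm$ and functions $n_k^\pm$ on $\R$ by
\begin{align*}
\mu_k^\pm&=|\widehat{\nabla\zeta_0^\pm}|(k,\cdot)+\int_0^T|\widehat{\nabla g}|(t',k,\cdot\mp t')\,dt',\\
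n_k^\pm&=|k||\hat\zeta_0^\pm|(k,\cdot)+\int_0^T|k||\hat g|(t',k,\cdot\mp t')\,dt'.
\end{align*}
Then $\int(\|\mu_k^\pm\|_1+\|n_k^\pm\|_1)\,dk\le C\|Y\|_{\cX_T}$, and \eqref{duh} gives
\begin{equation}\label{major}
|\widehat{\nabla\zeta^\pm}|(t,k,\cdot)\le\mu_k^\pm(\cdot\pm t),\qquad |k||\hat\zeta^\pm(t,k,s)|\le n_k^\pm(s\pm t).
\end{equation}
This bounds $\zeta^\pm$ in $\cB$, and hence $Y_s=(\zeta^+-\zeta^-)/2$ in $\cA$. Integrating $L_-Y=\zeta^-$ along $s+t=\mathrm{const}$, we get
\[
\sup_s|\widehat{\nabla_yY}(t,k,s)|\le\sup_s|\widehat{\nabla_yY_0}(k,s)|+C\|n_k^-\|_1 .
\]
This proves \eqref{p1}. For \eqref{p2} and \eqref{p3}, apply \eqref{major} and \eqref{null} at each pair of frequencies and integrate over the frequencies. The continuity follows because the $s$-derivative of $\widehat{\nabla_yY}$ is integrable in $s$.
\end{proof}

\subsection{Reduction of the equations}

Let $\cD$ be the symmetric trilinear form on $3\times3$ matrices with $\cD(A,A,A)=6\det A$. For $Y\in\cX_T$ and $g=\Box Y$, define $\cE(Y)=(\Omega,Q)$ by
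\begin{equation}\label{E}
\Omega=\sum_{i=1}^3dg_i\wedge dX_i,\qquad
Q=\tfrac12\cD(\nabla g,\nabla X,\nabla X)+\cD(\nabla Z^+,\nabla Z^-,\nabla X).
\end{equation}
Each monomial here contains exactly one $s$-derivative, so two measures are never multiplied.

\begin{Lemma}\label{lem2}
{\rm(i)} We have $\cE(Y)=\cE_1(Y)+\cE_2(Y,Y)+\cE_3(Y,Y,Y)$, where $\cE_j$ is a symmetric $j$-linear map from $\cX_T$ to $\cS_T$ of norm at most $C$. Moreover, $\cE$ is a continuous polynomial jointly in $Y\in\cX_T$ and in $h^\pm\in BV$, monotone or not.

{\rm(ii)} If the data satisfy \eqref{constr}, then $X$ solves \eqref{lag} on $(0,T)$, for some $p$, if and only if $\cE(Y)=0$.
\end{Lemma}

\begin{proof}
The monomials have one of the forms
\[
\nabla g\,\nabla X,\qquad \nabla g\,\nabla X\,\nabla X,\qquad
\partial_sZ^\pm\,\nabla_y\zeta^\mp\,\nabla_yX,\qquad \nabla_y\zeta^+\,\nabla_y\zeta^-\,\partial_sX .
\]
None is independent of $Y$. Since $|\nabla\bar X|\le C$, the bounds in (i) follow from \eqref{alg} and Lemma \ref{lem1}. The profiles enter polynomially, through $\Phi_s$ and $dh^\pm$.

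Let $J=\det\nabla X$. We claim that, in the sense of distributions,
\begin{equation}\label{ident}
\Omega=d(g\cdot dX),\qquad \Box J=Q,
\end{equation}
where $J$ has initial values $\det\nabla X_0$ and $\dv\big(\adj(\nabla X_0)X_1\big)$. If $X$ is mollified in $(y,s)$, these identities follow from the Leibniz rule, $\Box=L_-L_+$ and the Piola identity. When the mollification is removed, $J$, $g\cdot dX$ and the initial values converge as distributions, by dominated convergence. It remains to pass to the limit in the monomials.

Fix $t$ and the frequencies of the factors. A monomial is then a product of the mollifications of one measure $\mu$, the factor carrying $\partial_s$, and of one or two functions of bounded variation. It converges weakly to the expected product if these functions do not jump at an atom of $\mu$. Now $\widehat{\partial_sX}$ has no atoms and $\widehat{\nabla_yX}$ has no jumps. So only the pair $\widehat{\partial_sZ^\pm}$, $\widehat{\nabla_y\zeta^\mp}$ needs attention. By \eqref{major}, the atoms of the first have $s\pm t$ in a fixed countable set, and the jumps of the second have $s\mp t$ in another. They can therefore meet for only countably many $t$.

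For fixed frequencies, the masses of the mollified monomials are dominated by a locally integrable function of $t$. After integration in $t$, they are dominated by an integrable function of the frequencies, by \eqref{major} and \eqref{null}. Two applications of dominated convergence prove \eqref{ident}.

In particular $\Omega$ is closed for every $Y$, and so is each of its homogeneous parts. This completes (i). By \eqref{ident}, $\Omega=0$ means that $(\nabla X)^Tg$ is a gradient. By \eqref{constr} and uniqueness for the one-dimensional wave equation, $Q=0$ means that $J=1$. This is (ii).
\end{proof}

Let $\cL g=\cE_1(Y)$, where $\Box Y=g$ and $Y$ has zero data. The columns of $\nabla\bar X$ are $e_1$, $e_2$ and $(\Phi_s,1)$. The only nonzero column of $\nabla L_\pm\bar X$ is the third, which is $(dh^\pm,0)$. Expanding the determinants, we find
\begin{equation}\label{L}
\cL g=\cL_0g-(0,\Lambda g_3),\qquad \Lambda g_3=dh^+\cdot\nabla_yI^-g_3+dh^-\cdot\nabla_yI^+g_3,
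\end{equation}
where
\[
\cL_0g=\Big(\sum_idg_i\wedge d\bar X_i,\ \nabla_y\cdot g'+\widetilde\partial g_3\Big),\qquad \widetilde\partial=\partial_s-\Phi_s\cdot\nabla_y .
\]
For $k\ne0$ put $\theta=k\cdot\Phi$. Let $\cG_k$ and $\cK_k$ be the integral operators in $s$ with kernels
\[
-\frac1{2|k|}e^{-|k||s-s'|}e^{i\theta(t,s)-i\theta(t,s')},\qquad
\frac12\sgn(s-s')\,e^{-|k||s-s'|}e^{i\theta(t,s)-i\theta(t,s')}.
\]
They map measures to $L^1$, with norms at most $|k|^{-2}$ and $|k|^{-1}$ respectively.

\begin{Lemma}\label{lem3}
Fix $t$, let $g\in\cB$, and let $(\Omega,r)=\cL_0g$. For almost every $k$,
\begin{equation}\label{dc}
|k|\|\hat g\|_1+\|\partial_s\hat g\|_1\le C\big(\|\hat\Omega\|_1+\|\hat r\|_1\big),\qquad
|k|\,\|\hat g_3-\cK_k\hat r\|_1\le C\|\hat\Omega\|_1 .
\end{equation}
If $\Phi_s(t,\cdot)=0$, every pair $(\Omega,r)$ in $\cM$ with $d\Omega=0$ is of this form.
\end{Lemma}

\begin{proof}
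For $j=1,2$ put $W_j=\Omega_{js}-\sum_{i\le2}(\Phi_s)_i\Omega_{ji}$. The equations read
\begin{equation}\label{sys}
\partial_1g_2-\partial_2g_1=\Omega_{12},\qquad \partial_jg_3-\widetilde\partial g_j=W_j,\qquad \nabla_y\cdot g'+\widetilde\partial g_3=r .
\end{equation}
At frequency $k$ we have $\widetilde\partial=e^{i\theta}\partial_se^{-i\theta}$, so $\widetilde\partial\cG_k=\cK_k$ and $\widetilde\partial\cK_k=1+|k|^2\cG_k$. With $\sigma=ik\cdot\hat g'$, the system \eqref{sys} gives
\[
\widetilde\partial\hat g_3=\hat r-\sigma,\qquad \widetilde\partial\sigma=-|k|^2\hat g_3-ik\cdot\hat W .
\]
The only integrable solution is
\begin{equation}\label{sol}
\hat g_3=\cK_k\hat r+\cG_k(ik\cdot\hat W),\qquad \sigma=-|k|^2\cG_k\hat r-\cK_k(ik\cdot\hat W).
\end{equation}
Since $|k||\hat g'|\le|\sigma|+|\hat\Omega_{12}|$, this bounds $|k|\|\hat g\|_1$ and proves the second estimate. The bound for $\partial_s\hat g$ is then read off from \eqref{sys}.

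Conversely, let $\Phi_s=0$ and $d\Omega=0$. Then $\partial_s\hat\Omega_{12}$ is a finite measure, so $\hat\Omega_{12}$ is an integrable function. Define $\hat g$ by \eqref{sol} and the first equation of \eqref{sys}. The last equation holds, and so does the component of the middle one along $k$. Its component along $k^\perp$ is the condition $d\Omega=0$.
\end{proof}

\subsection{Energy estimates}

The next lemma describes how one Alfv\'en wave of frequency $|k|=1$ crosses a large profile of the other family. Put
\[
K(x)=\tfrac12\sgn(x)e^{-|x|},\qquad \delta=\frac1{96M^2}.
\]

\begin{Lemma}\label{energy}
Let $q\in C^1(\R)$ be monotone, with $q'$ bounded and $\|q'\|_1\le M$. Let $\phi\in C([0,\infty);L^2(\R))$ solve
\begin{equation}\label{one}
D\phi=K*(iq'\phi),\qquad D=\partial_t+2\partial_x+iq(x),
\end{equation}
with $|\phi(0,x)|\le e^{-|x-x_0|}$. Then
\begin{equation}\label{loc}
|\phi(t,x)|\le Ce^{-\delta|x-x_0-2t|}.
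\end{equation}
\end{Lemma}

\begin{proof}
Complex conjugation changes $q$ into $-q$, so we may assume $q'\ge0$. We may also assume $q'\not\equiv0$, since otherwise the result is clear. Split $\phi=\phi^0+\varphi$, where $D\phi^0=0$ and $\varphi(0)=0$. Then $|\phi^0|\le e^{-|x-x_0-2t|}$. Let $p=-\frac12e^{-|\cdot|}*(iq'\phi)$, so that
\begin{equation}\label{press}
p_x=K*(iq'\phi),\qquad p_{xx}-p=iq'\phi .
\end{equation}
As $p$ is continuous in time with values in $H^2$, so is $\varphi$ with values in $H^1$, and
\[
D\varphi=p_x,\qquad D\varphi_x=p+iq'\phi^0 .
\]
Note that $\phi^0$ is not differentiated. The density $e=|\varphi|^2+|\varphi_x|^2$ satisfies
\begin{equation}\label{dens}
(\partial_t+2\partial_x)e=2\partial_x\re(p\bar\varphi)+2\re(iq'\phi^0\bar\varphi_x).
\end{equation}

Put $\beta=6\delta=1/(16M^2)$ and $m=e^{-|\cdot|}*q'$. Then $0<m\le M$ and $\|m\|_1\le2M$. For $R>0$ define
\[
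w=\exp\big(2\delta\min\{|x-x_0-2t|,R\}\big),\qquad a(x)=1+\int_x^\infty(q'+\beta m).
\]
We have $(\partial_t+2\partial_x)w=0$, $|w_x|\le2\delta w$ and $1\le a\le3M$. Multiplying \eqref{dens} by $wa$ and integrating in $x$ gives
\begin{equation}\label{enid}
\frac d{dt}\int wae+2\int wq'e+2\beta\int wme=R_1+R_2+R_3+R_4,
\end{equation}
where
\begin{align*}
R_1&=2\int wq'\re(p\bar\phi),& R_2&=-2\int wq'\re\big(p\overline{\phi^0}\big),\\
R_3&=2\int(\beta wm-w_xa)\re(p\bar\varphi),& R_4&=2\int wa\re(iq'\phi^0\bar\varphi_x).
\end{align*}

Set $E_0=\int wq'|\phi^0|^2$ and $S=\int wq'e+E_0$, so that $\int wq'|\phi|^2\le2S$. Both $|p|$ and $|p_x|$ are at most $\Pi=\frac12e^{-|\cdot|}*(q'|\phi|)$. By the Cauchy--Schwarz inequality,
\[
\Pi^2\le\tfrac14m\,\big(e^{-|\cdot|}*(q'|\phi|^2)\big).
\]
Since $w(x)\le e^{|x-x'|/2}w(x')$, it follows that
\begin{equation}\label{Pi}
\int\frac{w\Pi^2}m\le2S,\qquad \sup_xw\Pi^2\le\frac M2S .
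\end{equation}

A direct estimate of $R_1$ would cost a factor $M$ and could not be absorbed. However, \eqref{press} gives $q'\bar\phi=i(\bar p_{xx}-\bar p)$, and $\int w(|p_x|^2+|p|^2)$ is real. Integration by parts therefore yields
\[
R_1=2\im\int w_xp\,\bar p_x,\qquad |R_1|\le4\delta\int w\Pi^2\le8\delta MS\le\frac S{12}.
\]
For the other terms, \eqref{Pi} gives
\begin{align*}
|R_2|&\le\sqrt2\,M(SE_0)^{1/2}\le\frac S4+2M^2E_0,\\
|R_3|&\le4\beta M\int w\Pi|\varphi|\le4\beta M(2S)^{1/2}\Big(\int wme\Big)^{1/2}\le\frac S4+2\beta\int wme,\\
|R_4|&\le6M(SE_0)^{1/2}\le\frac S4+36M^2E_0 .
\end{align*}
Inserting these bounds into \eqref{enid}, we obtain
\[
\frac d{dt}\int wae+\int wq'e\le39M^2E_0 .
\]
The low order term on the right is integrable in time, because
\[
\int_0^\infty E_0\,dt\le\int q'(x)\int_\R e^{-|x-x_0-2t|}\,dt\,dx\le M .
\]
Hence $\sup_xw|\varphi|^2\le2\int we\le78M^3$. Letting $R\to\infty$ and adding $\phi^0$ proves \eqref{loc}.
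\end{proof}

\begin{rem}\label{jet}
A profile that is not monotone can trap a wave. Let $c>1$ solve $c\log c=3\pi/2$, and put $l=\log c$. Take the jet profile $q=2c$ on $(0,l)$ and $q=-2c$ elsewhere. Let $\phi=e^x$ for $x\le0$, let $\phi=-ie^{l-x}$ for $x\ge l$, and let
\[
\phi=\frac{e^x}{1+ic}-\frac{ic\,e^{-x}}{1-ic}+\frac{2ic\,e^{-icx}}{1+c^2}\qquad(0\le x\le l).
\]
Using $e^l=c$ and $e^{-icl}=i$, one checks that $\phi$, $\phi'$ and $p=2\phi''+iq\phi'$ are continuous, and that $p'=2\phi'+iq\phi$. Then \eqref{press} holds, so $\phi$ is a stationary solution of \eqref{one}. It contradicts \eqref{loc}. We make no claim about the nonlinear stability of such jets.
\end{rem}

\section{Proof of Theorem \ref{main}}\label{sec3}

The main step is to invert $\cL$. By \eqref{L} and Lemma \ref{lem3}, this reduces at each frequency to a scalar equation for $\hat g_3$, which we first treat for $|k|=1$.

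Let $q^\pm$ be real monotone functions with $\sup|q^\pm|+\mathrm{TV}(q^\pm)\le M$. Let $\theta(t,s)$ be real with $L_\pm\theta=q^\pm(s\pm t)$. Let $\cK$ have the kernel $K(s-s')e^{i\theta(t,s)-i\theta(t,s')}$, and write $\|\cdot\|_{1,T}$ for the total mass on $(0,T)\times\R$. For a scalar function $g(t,s)$ define
\[
\cT g=\cK\big[i\,dq^+(s+t)\,I^-g+i\,dq^-(s-t)\,I^+g\big].
\]
By \eqref{null},
\begin{equation}\label{flux0}
\|dq^\pm(s\pm t)\,I^\mp g\|_{1,T}\le\tfrac12M\|g\|_{1,T}.
\end{equation}
So $\cT$ is bounded on $L^1((0,T)\times\R)$, but it need not be small.

\begin{prop}\label{prop}
For all $T\in(0,\infty]$ and $g\in L^1((0,T)\times\R)$,
\[
\|g\|_{1,T}\le C\|g-\cT g\|_{1,T}.
\]
\end{prop}

We prove this in the next two subsections, at first for smooth $q^\pm$ with bounded derivatives $\dot q^\pm$. These are always evaluated at $s\pm t$. Put $f=g-\cT g$ and
\[
\phi^\pm=I^\pm\cT g,\qquad F^\pm=|\dot q^\pm||\phi^\mp|,\qquad \nu=i\dot q^+I^-f+i\dot q^-I^+f .
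\]
By \eqref{flux0}, $F^\pm$ are integrable and $\|\nu\|_{1,T}\le M\|f\|_{1,T}$. Since $g=\cT g+f$,
\begin{equation}\label{two}
L_+\phi^-=L_-\phi^+=\cT g=\cK\big[i\dot q^+\phi^-+i\dot q^-\phi^++\nu\big],\qquad \phi^\pm(0)=0 .
\end{equation}

\subsection{Control of each family by the high order energy}

As $K\in L^2$, we have $\cT g\in L^1(0,T;L^2)$, so $\phi^\pm$ are continuous in time with values in $L^2$. In the variable $x=s+t$, the function $\phi=e^{-i\theta}\phi^-$ solves
\[
D\phi=K*(iq'\phi)+K*\widetilde\nu,\qquad q=q^+,\qquad |\widetilde\nu|\le F^-+|\nu| .
\]
The equation \eqref{one} generates a group on $L^2$, being a bounded perturbation of transport. At each time $t'$, the source $K*\widetilde\nu$ is a superposition of the functions $K(\cdot-x')$, and Lemma \ref{energy} applies to each of them. Since $x-2t=s-t$, Duhamel's formula gives, almost everywhere,
\begin{equation}\label{minus}
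|\phi^-(t,s)|\le C\int_0^t\!\!\int e^{-\delta|(s-t)-(s'-t')|}\,(F^-+|\nu|)(t',s')\,ds'dt' .
\end{equation}
The reflection $s\mapsto-s$ exchanges the two families. It preserves the form of the equation, because $K$ and the derivative of the profile both change sign. Hence also
\begin{equation}\label{plus}
|\phi^+(t,s)|\le C\int_0^t\!\!\int e^{-\delta|(s+t)-(s'+t')|}\,(F^++|\nu|)(t',s')\,ds'dt' .
\end{equation}

\subsection{Control of the low order fluxes}

Let $N(t)=\|F^-\|_{1,t}+\|\nu\|_{1,T}$. Integrate \eqref{minus} along a line $s+t=\xi$. For almost every $\xi$ this gives the flux bound
\begin{equation}\label{flux}
\int_0^t|\phi^-(t',\xi-t')|\,dt'\le CN(t).
\end{equation}
Since $\dot q^+$ depends only on $\xi$, it follows that $\|F^+\|_{1,t}\le CN(t)$. Using \eqref{flux} in \eqref{plus}, we also get
\[
|\phi^+(t,s)|\le CN(t)\,m^+(s+t)+Cn(s+t),
\]
where
\[
m^+=e^{-\delta|\cdot|}*|\dot q^+|,\qquad n(\xi)=\int_0^T\!\!\int e^{-\delta|\xi-s'-t'|}|\nu|\,ds'dt' .
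\]
Here $\|m^+\|_1\le C$ and $\|n\|_1\le C\|\nu\|_{1,T}$. Multiply by $|\dot q^-(s-t)|$, integrate, and apply \eqref{null} to the term with $n$. The result is
\[
N(t)\le C\|\nu\|_{1,T}+C\int_0^t\alpha(t')N(t')\,dt',\qquad \alpha(t)=\int m^+(s+t)\,|\dot q^-(s-t)|\,ds .
\]
The function $\alpha$ measures the overlap of the two large profiles. By \eqref{null} again, $\int_0^\infty\alpha\le C$. Gronwall's inequality gives $N(T)\le C\|\nu\|_{1,T}$. By \eqref{two},
\[
\|\cT g\|_{1,T}\le\|F^+\|_{1,T}+\|F^-\|_{1,T}+\|\nu\|_{1,T}\le C\|f\|_{1,T}.
\]
This proves Proposition \ref{prop} for smooth profiles.

For general profiles, convolve $q^\pm$ and $\theta$ in $s$ with a nonnegative mollifier $\chi_\tau$ supported in $[-\tau,\tau]$. The hypotheses are preserved with the same $M$. Call the new operators $\cK^\tau$ and $\cT^\tau$. In terms of kernels,
\[
\cK^\tau[\dot q^+_\tau I^-g](t,s)=\int\chi_\tau(b)\int\cK^\tau(t,s,s'+b)\,I^-g(t,s'+b)\,dq^+(s'+t)\,db,
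\]
and similarly for the other family. Since $K$ has bounded variation and $|\theta_s|\le M$,
\[
\|\cK^\tau(t,\cdot,s'+b)-\cK(t,\cdot,s')\|_1\le C\tau\qquad(|b|\le\tau).
\]
Together with \eqref{flux0}, this yields
\[
\|\cT^\tau g-\cT g\|_{1,T}\le C\tau\|g\|_{1,T}+C\sup_{|b|\le\tau}\|g(\cdot,\cdot+b)-g\|_{1,T}\longrightarrow0 .
\]
The constant in the smooth case depends only on $M$, so Proposition \ref{prop} follows. \qed

\subsection{Global existence}

We first show that
\begin{equation}\label{iso}
\cL:\cN_T\to\cS_T\ \text{is an isomorphism},\qquad \|\cL^{-1}\|\le C .
\end{equation}
Let $g\in\cN_T$ and $\cL g=(\Omega,r)$. By \eqref{L}, $\cL_0g=(\Omega,r+\Lambda g_3)$. So \eqref{dc} gives
\[
|k|\,\big\|\hat g_3-\cK_k\widehat{\Lambda g_3}\big\|_{1,T}\le C\big(\|\hat\Omega\|_{1,T}+\|\hat r\|_{1,T}\big).
\]
In the variables $(|k|t,|k|s)$, the operator $\hat g_3\mapsto\cK_k\widehat{\Lambda g_3}$ is $\cT$, with
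\[
q^\pm(\xi)=\frac k{|k|}\cdot h^\pm\Big(\frac\xi{|k|}\Big).
\]
By \eqref{mono}, these functions satisfy the hypotheses of Proposition \ref{prop} for every $k\ne0$. That proposition and \eqref{null} give
\[
\|\widehat{\Lambda g_3}\|_{1,T}\le M|k|\,\|\hat g_3\|_{1,T}\le C\big(\|\hat\Omega\|_{1,T}+\|\hat r\|_{1,T}\big).
\]
Apply the first estimate in \eqref{dc} and integrate in $k$. We obtain $\|g\|_{\cN_T}\le C\|\cL g\|_{\cS_T}$.

The same bound holds for the profiles $\lambda h^\pm$, $0\le\lambda\le1$, and the corresponding operators are affine in $\lambda$. For $\lambda=0$ the operator is onto, by Lemma \ref{lem3}. The method of continuity proves \eqref{iso}.

Now let $Y^{\rm f}$ be the free wave with data $(Y_0,Y_1)$. For $g\in\cN_T$, let $Y$ have the same data and satisfy $\Box Y=g$. The equation $\cE(Y)=0$ is equivalent to
\begin{equation}\label{fix}
g=\Psi(g):=-\cL^{-1}\big(\cE_1(Y^{\rm f})+\cE_2(Y,Y)+\cE_3(Y,Y,Y)\big).
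\end{equation}
By Lemma \ref{lem2} and \eqref{iso}, there is $C_0=C_0(M)$ such that, in the norm of $\cN_T$,
\begin{equation}\label{contr}
\begin{aligned}
\|\Psi(g)\|&\le C_0\varepsilon+C_0(\varepsilon+\|g\|)^2,\\
\|\Psi(g)-\Psi(\widetilde g)\|&\le C_0(\varepsilon+\|g\|+\|\widetilde g\|)\,\|g-\widetilde g\|,
\end{aligned}
\end{equation}
whenever $\varepsilon,\|g\|,\|\widetilde g\|\le1$. Choose $r_0$ small and then $\varepsilon_0$ much smaller than $r_0$, both depending only on $M$. Then $\Psi$ is a contraction of the ball $\|g\|\le r_0$, and its fixed point satisfies $\|g\|\le C\varepsilon\le r_0/2$. By multilinearity, the fixed point is a Lipschitz function of the data. Take $T=\infty$. Lemma \ref{lem2}(ii) shows that $X$ solves \eqref{lag}, and \eqref{p1} gives \eqref{bound}.

For uniqueness, consider any solution in the stated class. It satisfies \eqref{fix} on every bounded interval. The function $T\mapsto\|g\|_{\cN_T}$ is continuous and tends to $0$ as $T\to0$. By \eqref{contr} it never takes the value $r_0$. Hence $g$ is the fixed point just found, on every bounded interval.

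By \eqref{duh},
\[
\zeta^\pm(t,y,s\mp t)=\zeta_0^\pm(y,s)+\int_0^tg(t',y,s\mp t')\,dt',
\]
and this converges in $\cB$. So the solution scatters.

It remains to return to Eulerian variables. We have $X=(\mathrm{id}+Y\circ\bar X^{-1})\circ\bar X$, and the Lipschitz constant of $Y\circ\bar X^{-1}$ is at most $C\varepsilon\le1/2$. So $X(t,\cdot)$ is a bi-Lipschitz, volume preserving map of $\R^3$. Define $u$ and $B$ by \eqref{flow}, and let $P=p\circ X^{-1}$. Then $\nabla P\circ X=-g$, which lies in $L^1(\R^+;L^\infty)$. For a test function $\varphi(t,x)$, the function $\psi=\varphi(t,X)$ is Lipschitz with compact support, and
\[
\psi_t=(\varphi_t+u\cdot\nabla\varphi)\circ X,\qquad \psi_s=(B\cdot\nabla\varphi)\circ X .
\]
Integrating these two identities gives $\dv u=\dv B=0$. Testing $\Box X=-\nabla P\circ X$ and $\partial_tX_s=\partial_sX_t$ against $\psi$, and changing variables, gives the weak forms of the two evolution equations in \eqref{mhd}. Theorem \ref{main} is proved. \qed

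\subsection{Fronts and higher regularity}

We first show that regularity of the data persists. By Lemma \ref{lem2}(i), $\cE$ is a smooth function of $g\in\cN_\infty$, of the data in $\cI$, and of $h^\pm\in BV$. At the solution, its derivative in $g$ is $\cL+O(\varepsilon)$, which is invertible. By the implicit function theorem, the nearby zeros of $\cE$ form a smooth graph over the data and the profiles.

Translate the data and the profiles by a small vector $b$ in $(y,s)$. This preserves \eqref{mono} and $\varepsilon$, and the translate of $g$ is a zero of the translated equation. The zero in the ball of radius $r_0$ is unique, so this translate lies on the graph. Therefore, if the translated data and profiles are $C^\ell$ functions of $b$, so is the translate of $g$, with values in $\cN_\infty$. We may also restrict $b$ to the $y$-directions. Applying \eqref{p1} to the derivatives of $Y$, we obtain two conclusions.

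\begin{itemize}
\item[(a)] If $\partial_y^\alpha(Y_0,Y_1)\in\cI$ for $|\alpha|\le\ell$, then $\sup_t\|\nabla\partial_y^\alpha Y\|_{\cA}<\infty$ for $|\alpha|\le\ell$.
\item[(b)] If all $(y,s)$-derivatives of the data lie in $\cI$, and $h^\pm$ are smooth with compactly supported derivatives, then all $(y,s)$-derivatives of $\nabla X$ and $X_t$ are bounded uniformly in time.
\end{itemize}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $\omega_t=ds+\delta_{s=t}+\delta_{s=-t}$. Let $\cN'$ be the closed subspace of those $g\in\cN_\infty$ with $\partial_s\hat g(t,k)\ll\omega_t$ for almost every $(t,k)$.

Take $g\in\cN'$. In the formula for $I^+g$, the atoms of $\partial_s\hat g(t')$ at $-t'$ are all moved to $s=-t$. Those at $t'$ are moved to $s=2t'-t$, and integration in $t'$ makes their contribution absolutely continuous. The case of $I^-g$ is symmetric. With the assumption on the data, this gives
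\begin{equation}\label{atoms}
\partial_s\hat\zeta^\pm(t,k)\ll ds+\delta_{s=\mp t}.
\end{equation}
Hence the argument of $\cL^{-1}$ in \eqref{fix} is absolutely continuous with respect to $\omega_t$. The equations \eqref{L} and \eqref{sys} express $\partial_s\Psi(g)$ through this argument, multiples of $dh^\pm$, and functions. So $\Psi(g)\in\cN'$. Iterating from $g=0$, we see that the fixed point lies in $\cN'$.

By \eqref{atoms} and dominated convergence in $k$, $\zeta^\pm(t)$ is continuous up to each side of the plane $s=\mp t$. It is $O(\varepsilon)$ by \eqref{bound}. This proves the statements about $u\pm B$.

The derivative $\nabla_yY$ is continuous and $O(\varepsilon)$. So $y\mapsto X(t,y,\mp t)$ parametrizes a $C^1$ graph of slope $O(\varepsilon)$, and (a) gives the higher regularity. The time derivative of this parametrization is $Z^\mp=(u\mp B)\circ X$. Finally, by \eqref{major},
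\[
\Big|\frac d{dt}\nabla_yX(t,y,\mp t)\Big|\le C\int n_k^\mp(\mp2t)\,dk,
\]
and the right side is integrable in $t$. This gives the convergence.
\end{proof}

\begin{rem}\label{KH}
We construct the classical Kelvin--Helmholtz data. Let $h^\pm=U=U_0\sgn s$ and $X_0=(y,s+\gamma(y))$. Then $B_0=e_3$ and $\det\nabla X_0=1$. We want $Y_1$ to satisfy \eqref{constr} and $\sum_idY_{1,i}\wedge dX_{0,i}=0$. The last condition makes the velocity irrotational off the sheet. Since $\Phi_s(0,\cdot)=0$, the two conditions together read
\[
\cL_0Y_1=\big(-dY_{1,3}\wedge d\gamma,\ \nabla\gamma\cdot(dU+\partial_sY_1')\big).
\]
If $\int|k||\hat\gamma|\,dk$ is small, Lemma \ref{lem3} and a Neumann series give a solution with $\|Y_1\|_{\cB}\le C\int|k||\hat\gamma|\,dk$. By \eqref{sys}, each term of the series has an $s$-derivative that is absolutely continuous on $s\ne0$. So Corollary \ref{cor1} applies.
\end{rem}

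\begin{proof}[Proof of Corollary \ref{cor2}]
Let $u_0$ and $B_0$ be the initial data. Let $X_0(y,\cdot)$ be the integral curve of $B_0$ that agrees with $\bar X(0,y,\cdot)$ for very negative $s$, and put $X_1=u_0\circ X_0$. Liouville's formula gives $\det\nabla X_0=1$. Since $\dv u_0=0$, the constraints \eqref{constr} hold.

The third component of $B_0$ is close to $1$. So each field line spends a bounded interval of $s$ in the slab outside which $B_0$ and $u_0$ are locally constant. Field lines that miss the ball $\{|x|<R\}$ are unperturbed. Hence $\partial_sY_0$ and $Y_1$ are smooth and supported in a fixed compact set. By smooth dependence for ordinary differential equations, their $C^3$ norms are at most $C_{h,R}\|(v_0,b_0)\|_{C^3}$. Also $\|\nabla_yY_0\|_{\cA}\le C\|\partial_sY_0\|_{\cB}$, because $Y_0=0$ for very negative $s$.

By \eqref{emb}, Theorem \ref{main} applies, and so does (b). Since $\det\nabla X=1$, all derivatives of $X(t,\cdot)^{-1}$ are bounded uniformly in time. The conclusion follows from \eqref{flow}.
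\end{proof}

\end{document}
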